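\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\mathbb}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{On the decomposition of the diagonal for intersections of a cubic with quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fiammengo and L\"uders proved that if a very general cubic $n$-fold has no decomposition of the diagonal, then neither has a very general $(2,3)$-complete intersection of dimension $n+1$. Under the same hypothesis we treat intersections of a cubic with $r$ quadrics in all dimensions from $n+1$ to $n+T(r)$, where $T(1)=2$ and $T(r)$ is at least a tower of exponentials of height $r-17$. As an application, a very general complex complete intersection of dimension $N\geq4$ that is cut out by at least $\log^*N+18$ nonlinear equations, not all quadratic, has no decomposition of the diagonal. Here $\log^*$ is the iterated logarithm.
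\end{abstract}

\section{Introduction}

A smooth projective variety $X$ admits a \emph{decomposition of the diagonal} if $\Delta_X$ is rationally equivalent to the sum of $X\times z$, for a zero-cycle $z$, and a cycle that does not dominate the first factor. The least positive multiple of $\Delta_X$ that decomposes in this way defines the \emph{torsion order} of $X$. Stably rational, retract rational and $\bb A^1$-connected varieties have torsion order one. Voisin \cite{V15} discovered that the existence of a decomposition can be disproved by degeneration. Her method was extended in \cite{CTP,Sch,LS}, among other places.

Fiammengo--L\"uders \cite[Thm.~1.1]{FL} proved the following cycle-theoretic version of a result of Nicaise--Ottem \cite{NO}. If a very general cubic of dimension $n\geq3$ has no decomposition of the diagonal, then for $d\geq4$ the same holds in dimension $n+1$ for very general hypersurfaces of degree $d$ and for very general complete intersections of type $(2,d-1)$.

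Since then, Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} have settled hypersurfaces of degree at least four in every dimension. Liang--Xu \cite{LX} have settled all complete intersections with an equation of degree at least four. The remaining content of the theorem of Fiammengo--L\"uders is therefore a statement about cubics: adding one quadric raises the dimension by one.

We show that quadrics raise the dimension much further. Put $\tow(j)=1$ for $j\leq0$ and $\tow(j+1)=2^{\tow(j)}$ for $j\geq 0$. Let $\log^*N$ be the least $j\geq0$ with $N\leq\tow(j)$, and set
$$T(r):=\max\{2,\ 2^{r-2},\ \tow(r-17)\}.$$

\begin{theorem}\label{main}
Let $n\geq3$, $d\geq4$ and $r\geq1$. Suppose that a very general complex cubic $n$-fold has no decomposition of the diagonal, and let
$$n+1\leq N\leq n+T(r).$$
Then a very general complete intersection of $r$ quadrics and a hypersurface of degree $d-1$ in $\bb P^{N+r+1}_{\bb C}$ has even or infinite torsion order. In particular it has no decomposition of the diagonal, and it is neither retract rational nor $\bb A^1$-connected. The same holds in dimension $N$ if the degrees are raised or further equations are added.
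\end{theorem}

The case $r=1$, $N=n+1$ is \cite[Thm.~1.1(ii)]{FL}. Engel--de Gaay Fortman--Schreieder \cite{EFS} have verified the hypothesis for $n=3$, so we obtain an unconditional statement.

\begin{corollary}\label{cor}
Let $X$ be a very general complex complete intersection of dimension $N\geq4$ and type $(d_0,\dots,d_r)$, where $r\geq 1$, $d_0\geq3$ and all $d_i\geq2$. If $N\leq 3+T(r)$, in particular if
$$r\geq\log^*N+17,$$
then $X$ has no decomposition of the diagonal.
\end{corollary}

\begin{remark}
For earlier results on complete intersections see \cite{CL}, \cite[Sec.~7]{NO} and \cite{LZ}. For the type $(2,\dots,2,3)$ the ranges of dimensions obtained there are, to our knowledge, linear in $r$. We have not optimized the constant $17$. For example, the proof covers all $4\leq N\leq2^{129}$ for $r=21$ and all $4\leq N\leq2^{2^{63}}$ for $r=22$.
\end{remark}

\begin{remark}
One expects that a very general $(2,3)$-complete intersection has no decomposition of the diagonal in any positive dimension. We do not prove this, and Corollary~\ref{cor} does not cover all dimensions for any fixed $r$.
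\end{remark}

\subsection{Outline of the proofs}

Let $f=0$ be an affine equation of the cubic. The degeneration in \cite{FL} is a double cone in the sense of \cite{Moe,LS}. It amounts to the equation $f=t(s+s^{-1})$, with one new variable $s$ and a parameter $t$. We replace $s+s^{-1}$ by a function $P$ of arbitrarily many new variables, subject to a condition that we call definiteness. The obstruction passes from $f=0$ to $f=tP$ by means of a pairing with values in the Chow groups of the cubic with coefficients in Milnor $K$-theory (Section~\ref{sec:definite}). The case $r=1$, $N=n+2$ uses a refinement of Voisin's theorem on the essential dimension of cubics (Section~\ref{sec:cubic}).

It remains to produce definite functions of many variables from one cubic and few quadrics. As in \cite{BBPZ,LX}, we degenerate to the normal bundle of a torus along which the equation is singular, with a subform of a Pfister form as its Hessian (Section~\ref{sec:config}). The new point is the following induction (Section~\ref{sec:large}). Given $w$ suitable coordinates on the torus, cubic terms alone produce about $2^w$ monomials. One further quadric turns these into about $2^{w/2}$ new suitable coordinates.

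\section{A cycle-theoretic obstruction for affine schemes}

We use a pointwise form of the affine specialization method of \cite{LS,LZ}. Throughout, $K$ denotes an algebraically closed field containing $\bb C$. For a field $L$ we write $L\{\!\{\tau\}\!\}=\bigcup_eL((\tau^{1/e}))$. The field $K\{\!\{\tau\}\!\}$ is again algebraically closed.

\begin{definition}
A separated $K$-scheme $X$ of finite type is \emph{$N$-obstructed} if there are a field $L\supset K$ and a point $x\in X(L)$ such that $X$ is smooth of dimension $N$ at $x$ and $[x]\neq0$ in $\CH_0(X_L)/2$.
\end{definition}

If an open subscheme of $X$ is $N$-obstructed, then so is $X$.

\begin{lemma}\label{specialize}
Let $W$ be a smooth $K$-variety of dimension $N+c$, and let $\mathcal X\subset W_{K[[\tau]]}$ be defined by $c$ equations. If the special fibre is $N$-obstructed, then so is $\mathcal X_{K\{\!\{\tau\}\!\}}$.
\end{lemma}

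\begin{proof}
Let $x$ be an $L$-point of the special fibre as in the definition. The equations have independent differentials at $x$, so $\mathcal X$ is smooth over $K[[\tau]]$ there, and $x$ lifts to an $L[[\tau]]$-point $\tilde x$. For every $e$, the specialization map \cite[\S20.3]{Ful} for $L[[\tau^{1/e}]]$ sends $[\tilde x]$ to $[x]$. Hence $[\tilde x]$ is nonzero modulo $2$ over each $L((\tau^{1/e}))$, and therefore over their union.
\end{proof}

\begin{lemma}\label{verygeneral}
Let $N\geq1$. Suppose that $c$ polynomials of degrees at most $d_1,\dots,d_c$ define an $N$-obstructed subscheme of $\bb A^{N+c}_K$. Then a very general complex complete intersection of dimension $N$ and type $(d_1,\dots,d_c)$ has even or infinite torsion order. The same holds if further positive degrees are appended to the type.
\end{lemma}

\begin{proof}
For each further degree add a variable $y$ and the equation $y=0$. Now add a new parameter to each coefficient in turn, applying Lemma~\ref{specialize} each time. After enlarging $K$, we obtain a projective complete intersection $X$ whose coefficients are algebraically independent over $\bb Q$ and whose affine part $X^\circ$ is $N$-obstructed.

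Let $x\in X^\circ(L)$ be as in the definition, and let $x_0\in X(K)$ lie at infinity. If the smooth variety $X$ had odd torsion order $e$, then $e([x]-[x_0])=0$ in $\CH_0(X_L)$. This gives $[x]=0$ in $\CH_0(X^\circ_L)/2$, a contradiction. Finally, $X$ and a very general complex member are both base changes of the geometric generic member over $\bb Q$. Extensions of algebraically closed fields do not change the torsion order.
\end{proof}

\section{Zero-cycles on cubics modulo norms}\label{sec:cubic}

From now on $C\subset\bb P^{n+1}_{\bb C}$ is a very general cubic, $n\geq3$, and we assume that $C$ has no decomposition of the diagonal. Recall that $2\Delta_C$ decomposes, because $C$ has a unirational parametrization of degree two.

\begin{theorem}[Voisin {\cite[Thm.~1.1 and the proof of Thm.~1.3]{V17}}]\label{voisin}
A very general cubic hypersurface admits a decomposition of the diagonal if it admits one in integral cohomology. The Hodge structure $H=H^n(C,\bb Q)_{\rm prim}$ is simple, with endomorphism ring $\bb Q$.
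\end{theorem}

Let $\lambda_0,\lambda_1,\lambda_2$ be very general linear forms, and consider
$$\pi:\widetilde C=\{\lambda_0y_0^2+2\lambda_1y_0y_1+\lambda_2y_1^2=0\}\subset C\times\bb P^1\longrightarrow C.$$
Choose a point $o\notin C$ at which all $\lambda_i$ vanish. On the chart $\lambda_0=1$ choose coordinates $(z,z')\in\bb A^1\times\bb A^n$ such that $z'$ is the projection from $o$. Then $C$ is given by a cubic polynomial $f(z,z')$ which is monic of degree three in $z$. Moreover $\pi$ is obtained by adjoining a square root of
$$h:=\lambda_1^2-\lambda_2\in\bb C[z'].$$
Let $V\subset\bb A^n$ be the open set where $h$ and the discriminant of $f$ are invertible. The scheme $Z=\{f=0\}\subset\bb A^1\times V$ is finite \'etale over $V$, and $\widetilde Z=\pi^{-1}(Z)$ is an \'etale double cover of $Z$. Let $L_0=\bb C(Z)$, and let $\delta\in Z(L_0)$ be the generic point.

\begin{proposition}\label{notnorm}
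The class $[\delta]$ does not lie in $2\CH_0(Z_{L_0})+\pi_*\CH_0(\widetilde Z_{L_0})$.
\end{proposition}

\begin{proof}
We first show that every morphism of Hodge structures $H\to H^n(\widetilde C,\bb Q)$ is a multiple of $\pi^*$. The divisor $\widetilde C$ is a very general member of a very ample linear system. Hence
$$H^n(\widetilde C,\bb Q)=H^n(C\times\bb P^1,\bb Q)\oplus H_{\rm van},$$
and the monodromy acts irreducibly on $H_{\rm van}$ \cite[Thm.~3.27]{VH}. At a very general point, Hodge morphisms remain Hodge morphisms under parallel transport. So the sum of the images of all morphisms $H\to H_{\rm van}$ is monodromy invariant. If it is nonzero, then $\dim H$ divides $\dim H_{\rm van}$.

A smooth cubic $m$-fold has Euler characteristic $\chi_m=m+1+(-1)^mb_m$, where $b_m=(2^{m+2}+2(-1)^m)/3$. Counting the fibres of $\pi$ for a general member with $\lambda_1=0$ gives $\chi(\widetilde C)=2(\chi_n-\chi_{n-1}+\chi_{n-2})$. The Lefschetz theorem gives $\chi(\widetilde C)=2n+(-1)^n(b_n+\dim H_{\rm van})$. Therefore $\dim H_{\rm van}=b_n+2^{n+1}$. This is not divisible by $\dim H=b_n$, because $b_n/2$ is odd and greater than one. The first claim follows.

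Put $\Lambda=\bb Z_{(2)}$. Since $3\in\Lambda^*$, the group $H^*(C,\Lambda)$ is the orthogonal sum of its primitive part $H_\Lambda$ and the span of the powers of the hyperplane class. A self-correspondence $\Gamma\in\CH_n(C\times C)$ acts on $H$ by a scalar $\mu(\Gamma)\in\Lambda$. The class $[\Gamma]-\mu(\Gamma)[\Delta_C]$ is a $\Lambda$-linear combination of products of linear sections.

Suppose that $\Gamma$ does not dominate the first factor and that $\mu(\Gamma)$ is odd. Then an odd multiple of $\Delta_C$ decomposes in cohomology, hence so does $\Delta_C$. This contradicts Theorem~\ref{voisin}. Thus $\mu(\Gamma)$ is even. By transposition the same holds if $\Gamma$ does not dominate the second factor.

If the proposition is false, then localization and spreading out give
$$\Delta_C=(\mathrm{id}\times\pi)_*W+2\Gamma_0+\Gamma_1+\Gamma_2,$$
where $W\in\CH_n(C\times\widetilde C)$ and $\Gamma_i$ does not dominate the $i$-th factor for $i=1,2$. By the first claim, $W_*|_H=\kappa\pi^*$ for some $\kappa\in\bb Q$. The integral Lefschetz theorem shows that $\pi^*H_\Lambda$ is a direct summand of $H^n(\widetilde C,\Lambda)$, so $\kappa\in\Lambda$. The first term therefore acts on $H$ by $2\kappa\in2\Lambda$. Applying $\mu$ gives $1\in2\Lambda$, which is absurd.
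\end{proof}

\section{Definite functions}\label{sec:definite}

We write $K_j$ for Milnor $K$-theory. Given a field $F\supset\bb C$ and a point of $V(F)$, let $\overline K_j(F)$ be the quotient of $K_j(F)/2$ by the norms from the \'etale algebra $F[\sqrt h]$. The sum of these groups is a module over $K_*(F)$. It vanishes if $h$ is a square in $F$.

Let $Y=\bb G_m^{1+q}\times\bb A^k$, with coordinates $s,x_1,\dots,x_q,v_1,\dots,v_k$. Put $\alpha=\{x_1,\dots,x_q\}$, which means $1\in K_0$ if $q=0$.

\begin{definition}
A regular function $P$ on $V\times Y$ is \emph{definite} if the following hold for every field $F\supset\bb C$ and every $(z',y)\in(V\times Y)(F)$.
\begin{enumerate}
\item[(D1)] If $P(z',y)\neq0$, then $\{sP\}\cdot\alpha=0$ in $\overline K_{q+1}(F)$.
\item[(D2)] Suppose that $F$ is complete for a discrete valuation with valuation ring $\mathcal O\supset\bb C$. If $z'\in V(\mathcal O)$, $P(z',y)\in\mathcal O$ and $\alpha\neq0$ in $\overline K_q(F)$, then $y\in Y(\mathcal O)$.
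\end{enumerate}
\end{definition}

\begin{theorem}\label{transfer}
Let $P$ be definite and let $K=\bb C\{\!\{t\}\!\}$. Then
$$X=\{f=tP\}\subset(\bb A^1\times V\times Y)_K$$
is $(n+\dim Y)$-obstructed.
\end{theorem}

The proof uses a variant of Merkurjev's pairing \cite{Mer}. For a field $L\supset\bb C$ let
$$A_0(Z_L,K_j)=\operatorname{coker}\Big(\bigoplus_{\text{curves }\Gamma\subset Z_L}K_{j+1}(L(\Gamma))\xrightarrow{\ \partial\ }\bigoplus_{\text{closed points }p\in Z_L}K_j(L(p))\Big).$$
Let $\mathcal A_j(L)$ be the quotient of $A_0(Z_L,K_j)/2$ by the image of $A_0(\widetilde Z_L,K_j)$. For a finite extension $E/L$, a point $p\in Z(E)$ and $\beta\in\overline K_j(E)$, the norm gives a well-defined class $[p,\beta]\in\mathcal A_j(L)$. Proposition~\ref{notnorm} says that $[\delta,1]\neq0$ in $\mathcal A_0(L_0)$.

We need three standard properties of cycle complexes; see \cite{Ros} or \cite[Ch.~IX]{EKM}.
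\begin{enumerate}[(a)]
\item Let $F/L$ be a function field in one variable, $p\in Z(F)$ and $\beta\in\overline K_{j+1}(F)$. Then $\sum_\omega[p(\omega),\partial_\omega\beta]=0$, where $\omega$ runs through the places of $F/L$ that have a centre on $Z$. This follows from the compatibility of norms with residues and, if $p$ is constant, from the reciprocity law.
\item For $z'\in V(E)$ and $\beta\in K_j(E)$ we have $\sum_{p\in Z_{z'}}[p,\beta]=0$. Indeed, this sum is pulled back from $A_0(V_L,K_j)$, which is a quotient of $A_0(\bb A^n_L,K_j)=0$.
\item The groups $\mathcal A_*(L)$ form a $K_*(L)$-module. There is a residue map $\mathcal A_{j+1}(L((u)))\to\mathcal A_j(L)$, the boundary map for $Z_{L[[u]]}$. It sends $[p,\beta]$ to $[p,\partial\beta]$ for $p\in Z(E)$ and $\beta\in K_{j+1}(E((u)))$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{transfer}]
\emph{Step 1: the pairing.} Let $X'=X\times_VZ$, a finite \'etale cover of $X$, and let $p:X'\to Z$ be the projection. On $X'$ we can factor
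$$f(z,z')=\xi\xi',\qquad\xi=z-z(p).$$
Since the roots of $f$ over $V$ are simple, $\xi$ and $\xi'$ have no common zero. For a point $x'$ of $X'$ with values in a field $F$, define $\beta(x')\in\overline K_{q+1}(F)$ by
$$\beta(x')=\{\xi\}\cdot\alpha\quad\text{if }\xi\neq0,\qquad\beta(x')=\{s\xi'\}\cdot\alpha\quad\text{if }\xi'\neq0.$$
The two expressions agree when both are defined, by (D1) and because $t$ is a square. For $L\supset K$ and a closed point $x\in X_L$, put
$$\Phi(x)=\sum_{x'\mapsto x}[p(x'),\beta(x')]\in\mathcal A_{q+1}(L).$$

\emph{Step 2: $\Phi$ factors through $\CH_0(X_L)/2$.} Let $F$ be the function field of a curve in $X_L$, and let $\varphi\in F^*$. Apply (a) to $\{\varphi\}\cdot\beta$ on each component of the preimage of the curve in $X'_L$. Group the terms according to the place $\omega$ of $F$ below them. The places $\omega$ that occur are those with a centre on $V$, and there are three cases.

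If $\omega$ has a centre on $X$, then at each place above $\omega$ one of the two expressions for $\beta$ is a symbol of units. These places together contribute $\Phi(\operatorname{div}\varphi)$.

If $z$ has a pole at $\omega$, then $\xi/z$ is a square in the completion at each place above $\omega$. The contribution is $\sum_{p\in Z_{z'(\omega)}}[p,\partial_\omega(\{\varphi,z\}\cdot\alpha)]$, which vanishes by (b).

In the remaining case $z$ and $z'$ are integral at $\omega$, hence so is $P=f/t$, but $y$ is not. By (D2), $\alpha$ vanishes in $\overline K_q(F_\omega)$, so the contribution is zero. Thus $\Phi(\operatorname{div}\varphi)=0$.

\emph{Step 3: a point with $\Phi\neq0$.} Let
$$L_1=L_0((x_q))\cdots((x_1))((s)),\qquad L=L_1\{\!\{t\}\!\}.$$
Define $x\in X(L)$ as follows. Take $y=(s,x_1,\dots,x_q,0,\dots,0)$ and $z'=z'(\delta)$, and let $z\in L_1[[t]]$ be the root of $f=tP$ that reduces to $z(\delta)$. This is a smooth point of $X$. We have
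$$\Phi(x)=[\delta,\{s\xi'\}\cdot\alpha]+\sum_{p\in Z_{z'},\ p\neq\delta}[p,\{\xi\}\cdot\alpha].$$
The elements $\xi'$ and $\xi$ in this formula are $t$-adic units, and their reductions are algebraic over $L_0$.

If $\Phi(x)=0$, then the right-hand side vanishes over some $L_1((t^{1/e}))$. Multiply it by $\{t^{1/e}\}$ and take residues at $t^{1/e},s,x_1,\dots,x_q$ in turn. The residue at $s$ kills the terms with $p\neq\delta$. We are left with $[\delta,1]=0$, contrary to Proposition~\ref{notnorm}.
\end{proof}

\begin{corollary}\label{onequadric}
For $N=n+1$ and $N=n+2$ there is an $N$-obstructed subscheme of $\bb A^{N+2}_K$ defined by a quadratic and a cubic polynomial.
\end{corollary}

\begin{proof}
Take $q=0$, $k=1$ and
$$P=s^{-1}\big(v^2-h(s+1)^2\big).$$
Then $sP$ is a norm from $F[\sqrt h]$, which gives (D1). In the situation of (D2) the unit $h$ is not a square. Writing $\omega$ for the valuation, we get
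$$\omega(P)=2\min\{\omega(v),\omega(s+1)\}-\omega(s).$$
This is negative unless $s$ is a unit and $v$ is integral. So $P$ is definite, and so is its restriction to $v=0$.

The scheme $\{f=tP\}$ is an open subscheme of
$$\{su=v^2-h,\ \ f=t(u-hs-2h)\}\subset\bb A^{n+4}_K.$$
Theorem~\ref{transfer} now gives the case $N=n+2$. Omitting $v$ gives the case $N=n+1$.
\end{proof}

\section{Configurations of monomials}\label{sec:config}

Let $M$ be a free abelian group of finite rank, written multiplicatively. The \emph{class} of an element of $M$ is its image in $\overline M=M\otimes\bb Z/2$, and $\equiv$ denotes equality of classes. For $S\subset M$, let $S^j$ be the set of products of $j$ elements of $S$.

\begin{definition}
A \emph{configuration} $(M,S,U)$ consists of $M$, a finite subset $S\subset M$ containing $1$, and a finite list $U$ of classes. Its \emph{size} is $\rk M+|U|$. It is \emph{admissible}, with respect to an element $\theta$, if
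\begin{enumerate}[(i)]
\item $\theta,\theta^{-1}\in S$;
\item the classes $1$, $\theta$ and the members of $U$ are pairwise distinct;
\item every nonzero homomorphism $M\to\bb Z$ takes a negative value on $S$.
\end{enumerate}
\end{definition}

The next lemma adapts Schreieder's arguments with Pfister forms \cite{Sch}, which go back to \cite{CTO}. Similar valuation estimates appear in \cite{Hot,BBPZ}.

\begin{lemma}\label{definite}
Let $(M,S,U)$ be admissible. Let $x_1,\dots,x_q$ be a basis of $M$, let $m_1,\dots,m_k\in M$ represent $U$, and put $g=\sum_{\sigma\in S}\sigma\in\bb C[M]$. Then
$$P=s^{-3}\Big(\sum_jm_jv_j^2+\theta g^2+s^4\Big)$$
is definite.
\end{lemma}

\begin{proof}
The Pfister form $\Pi=\bigotimes_i\langle1,x_i\rangle$ has one diagonal entry for each class in $\overline M$. By (ii), $s^3P$ is a value of $\Pi$. Signs play no role, as $-1$ is a square. The symbol of an isotropic Pfister form vanishes modulo $2$ \cite{EL}. Applied to $\langle1,s^3P\rangle\otimes\Pi$, this gives (D1).

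In the situation of (D2), the form $\Pi$ is anisotropic over $F$. Let $\omega$ be the valuation. The valuation of a value of $\Pi$ is the minimum of the valuations of its diagonal terms. Indeed, otherwise we could make the value zero by multiplying a minimal term by a principal unit, and principal units are squares.

Let $\ell:M\to\bb Z$ be induced by $\omega$, and put $\ell_0=\min\ell(S)\leq0$. We claim that $\omega(g)=\ell_0$. If not, the minimal terms of $g$ cancel. Then $j=\rk\ker\ell$ is positive, and the residues of a basis of $\ker\ell$ are algebraically dependent over $\bb C$. They generate a $C_{j-1}$-field by the theorem of Tsen--Lang, so their $j$-fold Pfister form is isotropic. Since $\ker\ell$ is a direct summand of $M$, Hensel's lemma makes a subform of $\Pi$ isotropic. This contradiction proves the claim.

Since $\theta^{-1}\in S$, we get $\omega(\theta g^2)\leq\ell_0$. Hence
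$$0\leq\omega(P)\leq\min\{\omega(s),\ \ell_0-3\omega(s)\}.$$
This forces $\omega(s)=\ell_0=0$. By (iii) we have $\ell=0$, and then $\omega(P)\geq0$ implies that all $v_j$ are integral.
\end{proof}

\begin{definition}\label{cost}
A configuration of size $D$ has \emph{cost $\rho$} if there is a chain of smooth complex varieties $B_0\supset B_1\supset\dots\supset B_p$ with the following properties.
\begin{enumerate}[(i)]
\item $B_0$ has dimension $D$ and is open in a subscheme of $\bb A^{D+\rho}$ defined by $\rho$ polynomials of degree at most two.
\item $B_i$ is the zero scheme in $B_{i-1}$ of functions $\varphi_{ij}$ whose differentials are independent along $B_i$. There are functions $m_{ij}$ on $B_{i-1}$ such that $\sum_jm_{ij}\varphi_{ij}^2$ is the restriction to $B_{i-1}$ of a polynomial $P_i$ of degree at most three.
\item $B_p\cong\Spec\bb C[M]$. On $B_p$, every element of $S$ is the restriction of a polynomial of degree at most one, and the $m_{ij}$ are elements of $M$ whose classes form the list $U$.
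\end{enumerate}
\end{definition}

\begin{proposition}\label{realize}
Suppose that there is an admissible configuration of size $D$ and cost $\rho$, and let $N=n+D+1$. Then for some $K$ there is an $N$-obstructed subscheme of $\bb A_K^{N+\rho+2}$ defined by $\rho+1$ polynomials of degree at most two and one of degree at most three.
\end{proposition}

\begin{proof}
The functions $s,sz,sz'$ and $u=s^2$ embed $A=\bb A^1\times V\times\bb G_m$ as an open subset of a quadric in $\bb A^{n+3}$. In these coordinates $s^3f$ is a cubic form. Hence there is a polynomial $G_p$ of degree at most three whose restriction to $A\times B_p$ is $\theta g^2+u^2-t^{-1}s^3f$. Take new parameters $\tau_p,\dots,\tau_1$, put $G_{i-1}=G_i+\tau_i^{-2}P_i$, and let
$$X_i=\Big\{G_i+\sum_{a\leq i}\sum_jm_{aj}v_{aj}^2=0\Big\}\subset A\times B_i\times\bb A^{D-\dim B_i}.$$
By Lemma~\ref{definite} and Theorem~\ref{transfer}, $X_p$ is $N$-obstructed.

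Consider the subscheme of $A\times B_{i-1}\times\bb A^{D-\dim B_i}$ given by the equation of $X_i$ together with the equations $\varphi_{ij}=\tau_iv_{ij}$. Its fibre at $\tau_i=0$ is $X_i$. Eliminating the $v_{ij}$ identifies its generic fibre with $X_{i-1}$. By Lemma~\ref{specialize} and descending induction, $X_0=\{G_0=0\}\subset A\times B_0$ is $N$-obstructed.
\end{proof}

We build configurations from the trivial one, of size and cost zero, by four operations.

\begin{lemma}\label{operations}
The following operations change the size and the cost as indicated.
\begin{enumerate}
\item[\rm(V)] Replace $M$ by $M\times y^{\bb Z}$ and add the new variable $y$ to $S$. The size grows by one and the cost is unchanged.
\item[\rm(Q)] Add $\sigma_1\sigma_2/\sigma_3$ to $S$, where $\sigma_i\in S$. The size is unchanged and the cost grows by one.
\item[\rm(R)] Let $\chi_1,\dots,\chi_l$ be part of a basis of $M$, and let $m_1,\dots,m_l\in M$. Append the classes of the $m_j$ to $U$ and pass to $M/\langle\chi_1,\dots,\chi_l\rangle$. The size is unchanged. If $\sum_jm_j(\chi_j-1)^2$ is a polynomial of degree at most three in the elements of $S$, then the cost is unchanged. If it is such a polynomial plus a product $Q_1Q_2$ of two polynomials of degree at most two, then the cost grows by one.
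\item[\rm(M)] Let $m\in S$ and $\mu\in M$ satisfy $m\mu\in S^2$ and $m\mu^2\in S^3$. Add $\mu$ to $S$ and append the class of $m$ to $U$. The size grows by one and the cost is unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
For (V), multiply all $B_i$ by $\bb G_m$. For (Q), lift the $\sigma_i$ to polynomials of degree at most one, remove the locus $\sigma_3=0$, and add a coordinate $u$ with the equation $\sigma_3u=\sigma_1\sigma_2$. For (R), append the subtorus $\{\chi_1=\dots=\chi_l=1\}$ to the chain. In the second case, first add a coordinate $u$ with the equation $u=Q_1$. For (M), apply (V) and then (R) with $\chi=y/\mu$, using
$$m\mu^2(\chi-1)^2=my^2-2(m\mu)y+m\mu^2.$$
\end{proof}

We call (M) the \emph{move} $m\to\mu$, and we say that it \emph{uses} the class of $m$. To keep a configuration admissible, we must never use a class twice.

\section{Large configurations of small cost}\label{sec:large}

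Recall the reflected Gray code. Start at the origin of $(\bb Z/2)^{k+1}$, with coordinates numbered $0,\dots,k$, and at step $i$ change the coordinate numbered $\operatorname{ord}_2(i)$, for $1\leq i<2^{k+1}$. This walk visits every point once.

\begin{lemma}\label{walk}
For $\rho\geq2$ and $2\leq D\leq2^{\rho-1}$ there is an admissible configuration of size $D$ and cost at most $\rho$.
\end{lemma}

\begin{proof}
Let $0\leq k\leq\rho-2$. Take variables $\theta,\nu,x_1,\dots,x_k$ and add their inverses, at cost $k+2$. Make the moves $x_j^{-1}\to\theta x_j$. The size is now $2k+2$.

Put $x_0=1$, $d_0=1$ and $d_i=\theta x_{\operatorname{ord}_2(i)}$ for $1\leq i<2^{k+1}$. Then $d_i$ and $d_i/d_{i-1}$ lie in $S$. Define $m_{-1}=\nu^{-1}$ and $m_i=d_i/m_{i-1}$, so that $m_0=\nu$. The identities
$$m_{i-1}m_i=d_i,\qquad m_{i-1}m_i^2=m_{i-2}\cdot d_i\cdot(d_i/d_{i-1})$$
allow the successive moves $m_0\to m_1\to\cdots$. They use distinct classes in the coset $\nu\langle\theta,x_1,\dots,x_k\rangle$, so the configuration stays admissible. We obtain every size from $2k+2$ to $2k+1+2^{k+1}$. These intervals cover the stated range.
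\end{proof}

For the induction we start with three variables $b,c,e$. Seven operations (Q) give
$$S_0=\{1,\ b,\ c,\ e,\ b^2,\ e^2,\ ce,\ c^2e,\ c^2/b,\ bce,\ (bce)^{-1}\}.$$
From now on $S\supset S_0$. A \emph{letter} is a pair $(x,a)$ with
$$x,\ ax,\ a,\ ab\in S,\qquad c/x\in S^2.$$

\begin{lemma}\label{step}
Let $\nu^{\pm1}\in S$, let $(x,a)$ be a letter, and let $\nu'=\nu x$ or $\nu'=\nu/x$. With one new variable and seven moves we can add $\nu'^{\pm1}$, $y$ and $\nu y$ to $S$, where the new group is $M\times y^{\bb Z}$. The classes used are
$$\nu,\quad\nu b,\quad\nu e,\quad\nu a,\quad\nu'c,\quad y,\quad\nu y.$$
If $\nu'=\nu x$, then $\nu b$ and $a/\nu$ are also added to $S$. If $\nu'=\nu/x$, then $a\nu$ is also added.
\end{lemma}

\begin{proof}
For $\nu'=\nu x$, add the variable $y$ and make the following moves in order.
$$\begin{array}{c|c|c}
m\to\mu&m\mu&m\mu^2\\ \hline
\nu^{-1}\to\nu y&y&\nu\cdot y\cdot y\\
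y\to\nu b&\nu y\cdot b&\nu y\cdot\nu\cdot b^2\\
\nu b\to a/\nu&ab&\nu^{-1}\cdot a\cdot ab\\
a/\nu\to\nu x&ax&\nu\cdot x\cdot ax\\
\nu y\to e/\nu&y\cdot e&y\cdot\nu^{-1}\cdot e^2\\
e/\nu\to\nu xc&x\cdot ce&\nu x\cdot x\cdot c^2e\\
\nu xc\to(\nu x)^{-1}&c&\nu^{-1}\cdot(c/x)
\end{array}$$
For $\nu'=\nu/x$, apply this to $\nu^{-1}$ and rename $y/\nu$ as $y$.
\end{proof}

\begin{definition}
A \emph{stage of width $w$} is a configuration with a decomposition $M=M^-\times H$, a basis $x_1,\dots,x_w$ of $H$, and elements $b,c,e,\theta,a_1,\dots,a_w\in M^-$, such that the following hold. We write $E$ for the subgroup of $\overline M$ generated by $b,c,e$, and $E_0=\{1,b,e,c,bc\}\subset E$.
\begin{enumerate}
\item[(S1)] The configuration is admissible with respect to $\theta$, we have $S_0\subset S$, and each $(x_i,a_i)$ is a letter.
\item[(S2)] $E$ has order eight, the classes $\theta$ and $\theta a_i$ are not in $E$, and the classes $a_i$ are not in $E_0$.
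\item[(S3)] $U$ contains none of the following \emph{reserved} classes:
\begin{itemize}
\item $\theta$, $\theta b$, $\theta e$ and $\theta a_1$;
\item the classes $\eta\gamma$ with $1\neq\eta\in\overline H$ and $\gamma\in\theta E_0\cup\{\theta a_1,\dots,\theta a_w,b,bc\}$;
\item the elements of $\overline H$ other than $x_1,\dots,x_w$.
\end{itemize}
\end{enumerate}
\end{definition}

\begin{lemma}\label{start}
There is a stage of width $8$, size $20$ and cost $16$.
\end{lemma}

\begin{proof}
To $S_0$ add variables $\theta,x_1,\dots,x_8$ and their inverses, and make the moves $x_i^{-1}\to cex_i$. Take $M^-=\langle b,c,e,\theta\rangle$ and $a_i=ce$. Then $U=(x_1,\dots,x_8)$, and (S1)--(S3) are immediate.
\end{proof}

\begin{proposition}\label{induction}
Suppose that there is a stage of width $w$, size $D$ and cost $\rho$. Let $2\leq l<2^{\lfloor w/2\rfloor}$ and $D'=D+8(l^2+2l)$.
\begin{enumerate}[(i)]
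\item There is a stage of width $l$, size $D'$ and cost $\rho+1$.
\item For $1\leq j\leq(l+1)^2$ there is an admissible configuration of size $D'+j$ and cost $\rho+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a walk through a square.} Write $H=H_1\times H_2$, where $H_1$ is generated by the first $\lfloor w/2\rfloor$ of the $x_i$ and $H_2$ by the others. Using the Gray code, choose $1=\eta_0,\dots,\eta_l\in H_1$ with distinct classes such that each $\eta_{i-1}/\eta_i$ is one of the generators. Choose $1=\eta'_0,\dots,\eta'_l\in H_2$ in the same way.

Traverse the cells $(i,j)\in\{0,\dots,l\}^2$ column by column, for $j=l,l-1,\dots,0$. Alternate the direction so that consecutive cells are adjacent and the walk ends with $(l,0),(l-1,0),\dots,(0,0)$. Put
$$\nu_{ij}=\theta'\eta_i\eta'_j,$$
where $\theta'\in\theta H$ is chosen so that the first cell carries $\theta$. After permuting the generators of $H_1$ in the choice of the $\eta_i$, we may assume that the first step multiplies by $x_1^{\pm1}$.

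Apply Lemma~\ref{step} to each of the $l^2+2l$ steps. The size becomes $D'$. The set $S$ now contains all $\nu_{ij}^{\pm1}$. For each $(i,j)\neq(0,0)$ it contains a new variable $y_{ij}$ and the element $\bar y_{ij}=\nu_{ij}y_{ij}$. It also contains $b\nu_{i0}$ for $i\geq1$, because each of the last $l$ steps multiplies by a generator.

\emph{Step 2: relations.} Since $\nu_{i0}\nu_{0j}=\nu_{00}\nu_{ij}$, we have
\begin{align*}
\sum_{i,j\geq1}\nu_{i0}\nu_{0j}(y_{ij}-y_{i0}y_{0j})^2
={}&\sum_{i,j\geq1}\big(\nu_{00}\,y_{ij}\,\bar y_{ij}-2\,y_{ij}\,\bar y_{i0}\,\bar y_{0j}\big)\\
&+\Big(\sum_{i\geq1}y_{i0}\bar y_{i0}\Big)\Big(\sum_{j\geq1}y_{0j}\bar y_{0j}\Big).
\end{align*}
Thus (R) imposes all $l^2$ relations $y_{ij}=y_{i0}y_{0j}$ at the cost of a single quadric. It uses the classes $\eta_i\eta'_j$ for $i,j\geq1$. Next, for $i\geq1$,
$$b\nu_{i0}\nu_{ii}\Big(y_{ii}-\frac c{b\nu_{i0}}\Big)^2=(b\nu_{i0})\cdot y_{ii}\cdot\bar y_{ii}-2c\cdot\bar y_{ii}+(c^2/b)\cdot\nu_{ii}\cdot\nu_{i0}^{-1}.$$
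So (R) imposes $y_{ii}=c/(b\nu_{i0})$ at no cost, using the class $b\eta'_i$. The resulting group is $M\times H'$, where $H'$ has the basis $x'_i=y_{i0}$, $1\leq i\leq l$. With $x'_0=1$, we have
\begin{equation}\label{yij}
y_{ij}=\frac{c\,x'_i}{b\,\nu_{j0}\,x'_j}\qquad(i\geq0,\ j\geq1).
\end{equation}

\emph{Step 3: no class is used twice.} The newly used classes that lie in $\overline M$ are the following.
\begin{enumerate}
\item[(A)] For each cell but the last, its element $\nu_{ij}$ times $1,b,e,a$, where $a$ belongs to the letter used to leave the cell. For each cell but the first, $\nu_{ij}c$. For $i\geq1$, the class $y_{ii}\equiv\nu_{i0}bc$.
\item[(B)] The classes $\eta_i\eta'_j$, $b\eta'_i$ and $\bar y_{ii}\equiv bc\,\eta'_i$, for $i,j\geq1$.
\end{enumerate}
All of them are nontrivial and reserved, so none was used before. In (A), different cells give different components in $\overline H$, and the classes belonging to one cell are distinct by (S2). The components in $\overline{M^-}$ lie outside $E$ for (A) and are $1,b,bc$ for (B). Hence all these classes are distinct.

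The other newly used classes have a nontrivial component in $\overline{H'}$. By \eqref{yij} they are
\begin{enumerate}
\item[(C)] $x'_j$, \ $\theta'\eta_j\,x'_j$, \ $bc\,\theta'\eta_j\,x'_ix'_j$ \ and \ $bc\,\eta_i\eta_j\eta'_j\,x'_ix'_j$, \ for $i\geq0$, $j\geq1$, $i\neq j$.
\end{enumerate}
These four types have the distinct components $1,\theta,bc\theta,bc$ in $\overline{M^-}$. Within one type, the component in $\overline{H'}$ determines the indices up to exchanging $i$ and $j$. The factor $\eta_j$, respectively $\eta'_j$, distinguishes the two orders. So these classes are distinct as well.

\emph{Step 4: the new stage.} We use the decomposition $M\times H'$, the element $\theta'=\nu_{00}$, and $a'_i=\nu_{i0}$. Each $(x'_i,a'_i)$ is a letter, since $a'_ix'_i=\bar y_{i0}$, $b\nu_{i0}\in S$ and $c/x'_i=y_{0i}\cdot(b\nu_{i0})$. The classes $\theta'$ and $a'_i$ have the nontrivial component $\eta'_l$ in $\overline{H_2}$, and $\theta'a'_i\equiv\eta_i$. This gives (S2).

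The classes $\theta'$, $\theta'b$, $\theta'e$ and $\theta'a'_2\equiv\eta_2$ were reserved in the old stage; note that $\eta_2$ is congruent to a product of two different generators. They do not occur in (A) or (B). After exchanging the indices $1$ and $2$ of the new letters, this gives the first item of (S3).

For the other two items we only have to examine (C). The only classes of (C) in $\overline{H'}$ are the $x'_j$. It remains to see that the components in $\overline M$ of the classes (C) avoid
$$\theta'E_0\cup\{\eta_1,\dots,\eta_l,b,bc\}.$$
This is clear for the first type. Comparing components in $\overline{M^-}$, the second and third types could only lie in $\theta'E_0$, which is excluded by $\eta_j\not\equiv1$. The fourth could only equal $bc$, which is excluded by $\eta'_j\not\equiv1$. This proves (S3).

A homomorphism to $\bb Z$ that is nonnegative on the new set $S$ vanishes on $M$. It then vanishes on $x'_i$, because $x'_i$ and $y_{0i}\in M\cdot(x'_i)^{-1}$ both lie in $S$. Together with Step~3 this gives (S1), and (i) is proved.

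\emph{Step 5: intermediate sizes.} We claim that $S$ contains a sequence $1=\sigma_0,\sigma_1,\dots,\sigma_{l^2+2l}$ with distinct classes and with $\sigma_{i-1}\sigma_i\in S$. Let $(x,a)$ be the letter of a step of the walk. For one of the two elements $\nu=\nu_{ij}^{\pm1}$ of the cell being left, $\nu x$ is an element of the next cell, again up to inversion. List these elements $\nu x$ in order. From the second step on, the preceding entry is $\nu^{\pm1}$. If it is $\nu^{-1}$, the product of the two entries is $x\in S$. If it is $\nu$, insert $a/\nu\in S$ between them; the products are then $a$ and $ax$. All entries have distinct nontrivial classes, by the argument for (A). Placing $1$ in front proves the claim.

Add a variable $\tau$ and its inverse, at cost one, and put $m_i=\tau^{(-1)^i}\sigma_i$. Then
$$m_{i-1}m_i=\sigma_{i-1}\sigma_i,\qquad m_{i-1}m_i^2=\tau^{(-1)^i}\cdot\sigma_i\cdot(\sigma_{i-1}\sigma_i).$$
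So we can make the moves $m_0\to m_1\to\dots\to m_{j-1}$. They use distinct classes, all involving $\tau$. This proves (ii).
\end{proof}

\section{Main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{verygeneral}, it suffices to find an $N$-obstructed subscheme of some $\bb A_K^{N+r'+1}$, with $r'\leq r$, defined by $r'$ polynomials of degree at most two and one of degree at most three. For $N\leq n+2$ this is Corollary~\ref{onequadric}. For $N\geq n+3$, Proposition~\ref{realize} reduces the problem to finding an admissible configuration of size $N-n-1$ and cost at most $r-1$. Lemma~\ref{walk} provides one if $N\leq n+2^{r-2}$. This settles all $r\leq20$.

Start with Lemma~\ref{start} and apply Proposition~\ref{induction}(i) repeatedly, with the largest possible $l$. For each $\rho\geq16$ we get a stage of cost $\rho$, width $w_\rho$ and size $D_\rho$, where
$$w_{16}=8,\qquad D_{16}=20,\qquad w_{\rho+1}=2^{\lfloor w_\rho/2\rfloor}-1,\qquad D_{\rho+1}=D_\rho+8(w_{\rho+1}^2+2w_{\rho+1}).$$
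In particular $w_{17}=15$, $w_{18}=127$, $w_{19}=2^{63}-1$ and $D_{18}=133124$.

We claim that for $\rho\geq18$, every size from $2$ to $D_\rho+2304$ is attained by an admissible configuration of cost at most $\rho+1$. For $\rho=18$ this follows from Lemma~\ref{walk}, as $D_{18}+2304<2^{18}$. For the induction step, apply Proposition~\ref{induction} to the stage of cost $\rho$, with $16\leq l\leq w_{\rho+1}$. It gives all sizes in the interval
$$\big[D_\rho+8(l^2+2l),\ D_\rho+8(l^2+2l)+(l+1)^2\big]$$
at cost at most $\rho+2$. The first interval starts at $D_\rho+2304$. There are no gaps, because $(l+1)^2\geq16l+24$ for $l\geq16$. The last interval extends beyond $D_{\rho+1}+2304$. This proves the claim.

Finally, $D_\rho\geq w_\rho\geq4\tow(\rho-15)$ for $\rho\geq19$. The second inequality holds for $\rho=19$, and it propagates because $2^{2m}-1\geq4\cdot2^m$ for $m\geq3$. For $r\geq21$ take $\rho=r-2$. Then every size from $2$ to $\tow(r-17)$ is attained at cost at most $r-1$, as required.
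\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A very general complex cubic threefold has no decomposition of the diagonal \cite[Cor.~1.4]{EFS}. Apply Theorem~\ref{main} with $n=3$. If $r\geq\log^*N+17$, then $N\leq\tow(r-17)\leq T(r)$.
\end{proof}

\end{document}
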